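\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathfrak B}
\newcommand{\D}{\mathfrak D}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ee}{\mathbf e}
\newcommand{\ct}[1]{\langle #1\rangle}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}
\title{Sums of three continuants with bounded partial quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the denominators of continued fractions whose partial quotients lie in a fixed finite alphabet. We prove the ternary form of Hensley's conjecture for every alphabet of Hausdorff dimension greater than $1/2$. In particular, every large integer is a sum of three denominators of fractions with partial quotients $1$ and $2$. The proof rests on an essentially sharp mean value estimate for exponential sums over numerators and denominators.
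\end{abstract}

\maketitle

\section{Introduction}

A recurring problem in the arithmetic of thin groups and semigroups is to decide which integers occur as matrix entries. One expects that congruences should govern the answer once the semigroup is large enough. The best known example comes from continued fractions. For a finite set $\A$ of positive integers, let $\D_\A$ be the set of denominators of the reduced fractions
$$[a_1,\dots,a_j]=1/(a_1+1/(a_2+\cdots+1/a_j)),\qquad a_i\in\A,$$
and let $\delta=\delta_\A<1$ be the Hausdorff dimension of the set of infinite continued fractions with digits in $\A$. Zaremba \cite{Za} conjectured that $\D_{\{1,\dots,5\}}$ contains every positive integer. About $N^{2\delta}$ of these fractions have denominator at most $N$, and Hensley \cite{H2} conjectured that $\D_\A$ contains all large integers as soon as $\delta>1/2$. This includes $\A=\{1,2\}$, for which $\delta=0.53128\ldots$ (see \cite{JP}). For general alphabets one must at least allow for congruence obstructions \cite{BK}.

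Bourgain and Kontorovich \cite{BK} showed that $\D_{\{1,\dots,50\}}$ has density one. After work of Frolenkov and Kan \cite{FK}, Huang \cite{Hu} replaced $50$ by $5$, and Kan \cite{Ka} proved that almost every locally represented integer lies in $\D_\A$ when $\delta>(\sqrt{40}-4)/3=0.7748\ldots$. Recent preprints of Shkredov \cite{Sh} and Zhang \cite{Zh} treat every denominator, with a very large alphabet. For $\delta$ near $1/2$, the result of \cite{BK} is that $\D_\A$ has $\gg N^{\delta+(2\delta-1)(1-\delta)/(5-\delta)-\epsilon}$ elements up to $N$. The exponent is $0.537\ldots$ for $\A=\{1,2\}$.

In this paper, we show that three summands suffice throughout the range $\delta>1/2$. To formulate this, put $A=\max\A$, let $\mathcal R$ be the set of the above fractions with $a_j=A$, and let $r(n)$ be the number of those with denominator $n$. For $\A=\{1,2\}$, these are exactly the fractions whose standard expansion has digits $1$ and $2$. Call $n$ \emph{$k$-admissible} if, modulo every $q$, it is a sum of $k$ elements of $\D_\A$.

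\begin{thm}\label{thm:main}
Let $\delta>1/2$. Every sufficiently large $3$-admissible integer is a sum of three elements of $\D_\A$. More precisely,
\begin{equation}\label{eq:asym}
\sum_{n_1+n_2+n_3=n}r(n_1)r(n_2)r(n_3)=\big(c_\A\mathfrak S(n)+o(1)\big)n^{6\delta-1},
\end{equation}
where $c_\A>0$, and $\mathfrak S(n)\asymp1$ for $3$-admissible $n$. Moreover, all but $o(N)$ of the $2$-admissible integers up to $N$ are sums of two elements of $\D_\A$. If $\A$ contains two consecutive integers, then every integer is $2$-admissible and $3$-admissible.
\end{thm}

For $\A=\{1,2\}$ the singular series is $\mathfrak S(n)=\prod_p(1-c_p(n)(p^2-1)^{-3})$, where $c_p$ is the Ramanujan sum. Theorem \ref{thm:main} does not prove Hensley's conjecture itself, and we have not computed how large $n$ must be. A density one theorem gives two summands by the pigeonhole principle, but we know of no earlier result with three summands for any alphabet of dimension close to $1/2$.

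The number of summands is dictated by the following mean value theorem. Put
$$p_0=\frac{2(1+\delta)}{\delta(1+2\delta)}.$$
Note that $p_0>4/3$, and that $p_0<3$ precisely when $\delta>1/2$.

\begin{thm}\label{thm:mean}
Let $\delta>1/2$ and $p>p_0$. Then
$$\int_0^1\Big|\sum_{n\le N}r(n)e(n\theta)\Big|^p\,d\theta\ll N^{2\delta p-1}.$$
\end{thm}

By Parseval's identity and H\"older's inequality, $\sum_{n\le N}r(n)^2\ll N^{4\delta-2/p}$ for $p>\max(2,p_0)$. Hence $\D_\A$ has $\gg N^{2/p}$ elements up to $N$. For $\A=\{1,2\}$ this raises the exponent $0.537$ to $0.715$. We derive Theorem \ref{thm:mean} from an estimate in two variables, which also gives the next result.

\begin{thm}\label{thm:2d}
Let $\delta>1/2$. Then
$$\int_0^1\!\!\int_0^1\Big|\sum_{b/n\in\mathcal R,\ n\le N}e(b\alpha+n\theta)\Big|^{2/\delta}d\alpha\,d\theta\ll N^{2+\epsilon}.$$
\end{thm}

This is best possible up to $N^\epsilon$. Indeed, a neighborhood of the origin contributes $\gg N^2$, and $N^2$ is also the size predicted by square root cancellation.

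Theorems \ref{thm:main} and \ref{thm:mean} are deduced in \S\ref{sec:setup} from a single minor arc estimate. Fix a smooth function $V$ with compact support in $(0,\infty)$, and write
$$S(\theta)=\sum_nr(n)V\Big(\frac nN\Big)e(n\theta),\qquad H(\theta)=\min_{q\ge1}\big(q+N\|q\theta\|\big).$$
By Dirichlet's theorem, $1\le H(\theta)\ll N^{1/2}$.

\begin{prop}\label{prop:main}
Let $\delta>1/2$ and $p>p_0$. There is $\eta>0$ such that, for all $H\ge1$,
$$\int_{H(\theta)\ge H}|S(\theta)|^p\,d\theta\ll N^{2\delta p-1}H^{-\eta}.$$
\end{prop}

\subsection{Outline of the proof}
As in \cite{BK}, we cut a continued fraction in two and write its denominator as a scalar product $w\cdot v$. Here $w$ runs over about $Q^\delta$ vectors of length $Q^{1/2}$. Thus $S(\theta)$ is essentially $\sum_wf(\theta w)$, where $f$ is the sum in Theorem \ref{thm:2d}. If $S$ is large at $Z$ separated points $\theta$, then $f$ is large on average over the points $\theta w$. This is impossible if those points are mostly distinct.

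A near coincidence $\theta w\approx\theta'w'$ forces $\theta$ to be close to a fraction with denominator $\Delta=\det(w,w')$. We cannot exclude this for an individual modulus $\Delta$. Instead, we detect the condition with the characters $e(l\Delta\theta)$, sum over $\Delta$, and treat $l$ and $\Delta$ as complementary divisors of one variable, as in work on the Barban--Davenport--Halberstam theorem \cite{Ho}. This shows that coincidences are rare up to $Q=Z^{1/(1+\delta)}$, which yields the exponent $p_0$.

We estimate $f$ by removing a few digits at a time. This moves the set where $f$ is large by toral automorphisms, and we must show that the set does not collapse. For locally dense sets we use orthogonality. For locally sparse sets we use the Furstenberg set theorem of Ren and Wang \cite{RW}. Projection theorems were applied to such actions by Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM}, and Furstenberg estimates were applied to Fourier restriction by Wang and Wu \cite{WW}. Our decomposition into scales follows Orponen and Shmerkin \cite{OS}.

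These steps lose a factor $N^\epsilon$, so small values of $H(\theta)$ need a separate argument. There we combine expansion with transfer operators, in the manner of \cite{BGS,MOW}.

We collect facts about continued fractions in \S\ref{sec:prelim}, and adapt the theorem of Ren and Wang in \S\ref{sec:furst}. In \S\ref{sec:setup} we reduce Proposition \ref{prop:main} to Propositions \ref{prop:large} and \ref{prop:small}. The average over $\Delta$ in \S\ref{sec:det} reduces the first of these to Proposition \ref{prop:res}, which is proved in \S\ref{sec:res}. The second is proved in \S\ref{sec:small}.

\section{Notation and Preliminary Results}\label{sec:prelim}

We assume from now on that $\delta>1/2$. Implied constants may depend on $\A$, $V$, $p$ and $\epsilon$. We write $\T=\mathbb R/\Z$ and $\ee=(0,1)^T$, and $\Gamma(q)$ denotes the principal congruence subgroup of $SL_2(\Z)$.

\subsection{Words}
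We identify a word $a_1\dots a_j$ in the alphabet $\A$ with the matrix
$$g=M_{a_1}\cdots M_{a_j}=\begin{pmatrix}b'&b\\n'&n\end{pmatrix},\qquad M_a=\begin{pmatrix}0&1\\1&a\end{pmatrix}.$$
Put $|g|=j$, $\ct g=n$, $x(g)=b/n=[a_1,\dots,a_j]$ and $y(g)=n'/n$. The transpose $g^T$ is the reversed word, and $y(g)=x(g^T)$. We have $\ct{gh}\asymp\ct g\ct h$. If $|g|\ge2$ and $v\ne0$ has non-negative entries, then $|gv|\asymp\ct g|v|$, and the ratio of the coordinates of $gv$ is $x(g)+O(\ct g^{-2})$. By Hensley \cite{H1},
\begin{equation}\label{eq:count}
\#\{g:\ct g\le Y\}\asymp Y^{2\delta}.
\end{equation}
Finally, $r(n)$ counts the words with $n(g)=n$, where $n(g)=\ct{gM_A}$.

\begin{lem}\label{lem:dir}
Let $\rho\ge1/P$. The number of words with $\ct g\asymp P^{1/2}$ and with $x(g)$ in a given interval of length $\rho$ is $O((\rho P)^\delta)$. The same holds for $y(g)$.
\end{lem}

\begin{proof}
We may assume $\rho\le1$. Write $g=g_1g_2$ with $\ct{g_1}\asymp\rho^{-1/2}$. Then $x(g_1)=x(g)+O(\rho)$. Distinct fractions $x(g_1)$ are $\gg\rho$ apart, and each has at most two expansions. So there are $O(1)$ choices for $g_1$, and \eqref{eq:count} counts the choices for $g_2$.
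\end{proof}

The next lemma is a form of the well-known temperedness of the action of $GL_2(\Z)$ on $\T^2$.

\begin{lem}\label{lem:temp}
Let $P\ge2$, and let $\B$ be a set of words with $\ct g\asymp P^{1/2}$. For $\phi\in L^2(\T^2)$,
$$\Big\|\sum_{g\in\B}\phi\circ g^{-T}\Big\|_2\ll P^{\delta/2}(\log P)\|\phi\|_2+P^\delta\Big|\int\phi\Big|.$$
\end{lem}

\begin{proof}
Let $0\ne v\in\Z^2$. If $|gv|\le P^{1/2}|v|/T$, then $T\ll P$ and $y(g)$ lies in a fixed interval of length $O(1/T)$. Summing over dyadic $T$ with Lemma \ref{lem:dir}, we get
$$\sum_{g\in\B}|gv|^{-\delta}\ll P^{\delta/2}(\log P)|v|^{-\delta}.$$
The same holds for $g^{-1}$, using $x(g)$. Now apply Schur's test with weight $|v|^{-\delta}$ to the non-zero Fourier coefficients.
\end{proof}

\subsection{Congruences}
Let $\Lambda$ be the group generated by the matrices $h'h^{-1}$ with $|h|=|h'|=2$. For $a\ne b$ in $\A$, it contains $M_bM_a^{-1}=\left(\begin{smallmatrix}1&0\\b-a&1\end{smallmatrix}\right)$ and the conjugate of this matrix by $M_a$. These two transvections fix $\ee$ and $M_a\ee$, which form a basis of $\Z^2$. Hence $\Lambda$ is Zariski dense in $SL_2$, and it equals $SL_2(\Z)$ if $b-a=1$.

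By strong approximation \cite{We}, there is $q_0$ such that the image of $\Lambda$ modulo every $q$ contains the image of $\Gamma(q_0)$. We take $q_0=1$ if $\A$ contains two consecutive integers. Bourgain and Varj\'u \cite[Theorem 1]{BV} proved that the Cayley graphs of a finitely generated Zariski dense subgroup modulo $q$ form an expander family, as $q$ runs over all positive integers. We use this in the following form.

\begin{lem}\label{lem:BV}
There is $c>0$ with the following property. Let $\Pi$ be a unitary representation of $GL_2(\Z)$ which is trivial on some $\Gamma(q)$ and has no non-zero $\Gamma(q_0)$-fixed vector. For each vector $z$ there are words $h,h'$ of length two with $|\Pi(h)^{-1}z-\Pi(h')^{-1}z|\ge c|z|$.
\end{lem}

We also need a complete exponential sum. Let $u\in\Z^2$ be primitive, $d\mid q$ and $(a,q)=1$. As $g$ runs over $g_0\Gamma(d)$ modulo $q$, the vector $gu$ runs uniformly over the primitive vectors modulo $q$ which are congruent to $g_0u$ modulo $d$. Working one prime at a time, we find that
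\begin{equation}\label{eq:local}
\underset{g\in g_0\Gamma(d)}{\rm Avg}\ e\Big(\frac{a\,\ee\cdot gu}q\Big)=e\Big(\frac{a\,\overline{q/d}\ \ee\cdot g_0u}d\Big)\prod_{p\mid q/d}\frac{-1}{p^2-1}
\end{equation}
if $q/d$ is squarefree and coprime to $d$, and that the average vanishes otherwise.

Words act on $[0,1]$ by M\"obius transformations. Put $J_g(x)=n'x+n$. By the Ruelle--Perron--Frobenius theorem and Bowen's formula (see \cite{PP}), there is a positive Lipschitz function $\omega$ such that the weights $p_g(x)=J_g(x)^{-2\delta}\omega(gx)/\omega(x)$ satisfy $\sum_{|g|=j}p_g(x)=1$. For a finite dimensional unitary representation $\Pi$, the transfer operator $\LL=\LL_{t,\Pi}$ has powers
$$\LL^jF(x)=\sum_{|g|=j}p_g(x)J_g(x)^{-it}\Pi(g)^{-1}F(gx).$$
For real $t$ it does not increase $\|F\|_\infty$. Since $J_g'/J_g\le1$ and $J_g^{-2}\ll2^{-j}$, we also have
\begin{equation}\label{eq:LY}
\Lip(\LL^jF)\ll(1+|t|)\|F\|_\infty+2^{-j}\Lip(F).
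\end{equation}

\begin{lem}\label{lem:equi}
Let $G_q$ be the group formed by the words modulo $q$. There is $C_\A>0$ such that, for fixed $q$ and $g_0\in G_q$,
$$\#\{g\equiv g_0\ ({\rm mod}\ q):n(g)\le Y\}\sim C_\A Y^{2\delta}/|G_q|.$$
\end{lem}

\begin{proof}
This is a standard renewal argument. Let $\Pi$ be an irreducible representation of $G_q$, and write $s=2\delta+it$. For $\Re s>2\delta$ and any vector $z$,
$$\sum_gn(g)^{-s}\Pi(g)^{-1}z=A^{-s}\omega(1/A)\big((1-\LL)^{-1}(z/\omega)\big)(1/A).$$
By \eqref{eq:LY} and Hennion's theorem \cite{He}, $\LL$ has essential spectral radius less than one for real $t$. So the series continues holomorphically past each point of the line $\Re s=2\delta$ where $1$ is not an eigenvalue.

Suppose that $\LL F=F\ne0$. By convexity, $|F|$ attains its maximum on the whole limit set of $\A$, and there $F(x)=J_g(x)^{-it}\Pi(g)^{-1}F(gx)$ for every word $g$. At the fixed point of $g$ this gives $\lambda_g^{it|G_q|}=1$, where $\lambda_g$ is the larger eigenvalue of $g$. If $t\ne0$, the words with $\ct g\le Y$ therefore have only $O(\log Y)$ different traces. Each trace accounts for $O(Y^{1+\epsilon})$ words by the divisor bound, which contradicts \eqref{eq:count}. So $t=0$. Then $|F(x)-F(x')|=|F(gx)-F(gx')|\to0$ as $|g|\to\infty$. Hence $F$ is a constant invariant vector on the limit set, and $\Pi$ is trivial.

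For trivial $\Pi$, the leading eigenvalue is simple and has negative derivative in $s$ (see \cite{PP}). Thus there is a simple pole at $s=2\delta$. The lemma follows from orthogonality and the Wiener--Ikehara theorem.
\end{proof}

Let $\pi_d$ be the right regular representation of $GL_2(\Z)$ on those functions on $GL_2(\Z)/\Gamma(d)$ which have mean zero on each coset of $\Gamma(d/p)$, for every prime $p\mid d$.

\begin{lem}\label{lem:gap}
There is $c>0$ such that, for all $d,j$ and all unit vectors $z,z'$,
$$\sum_{|g|=j}\ct g^{-2\delta}\big|(\pi_d(g)z,z')\big|^2\ll e^{-cj}+d^{-1/2}.$$
\end{lem}

\begin{proof}
First let $\Pi$ be as in Lemma \ref{lem:BV}, and take $t=0$. Write $g=g'h$ with $|h|=2$, and replace $F(gx)$ by $F(g'0)$. For fixed $g'$ the weights $p_{g'h}(x)$ are comparable. So Lemma \ref{lem:BV} and the parallelogram law give
$$\|\LL^jF\|_\infty\le(1-c')\|F\|_\infty+O(2^{-j}\Lip(F)),$$
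with $c'>0$ independent of $j$ and $\Pi$. We fix a large $j$ and iterate this together with \eqref{eq:LY}. It follows that the powers of $\LL$ decay exponentially, uniformly in $\Pi$. Taking $F$ to be a constant vector divided by $\omega$, we obtain $\|\sum_{|g|=j}\ct g^{-2\delta}\Pi(g)\|\ll e^{-cj}$.

Now $|(\pi_d(g)z,z')|^2$ is a matrix coefficient of $\pi_d\otimes\bar\pi_d$. The bound just proved covers the orthogonal complement of the $\Gamma(q_0)$-fixed vectors. By Schur's lemma, the fixed vectors contribute $O(1/D)$, where $D$ is the least dimension of an irreducible $\Gamma(q_0)$-subrepresentation of $\pi_d$.

Consider an irreducible representation of $SL_2(\Z/p^\nu)$ which is non-trivial on $\Gamma(p^{\nu-1})$. Modulo $p^\nu$, that subgroup is generated by conjugates of $\left(\begin{smallmatrix}1&p^{\nu-1}\\0&1\end{smallmatrix}\right)$. So $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ has an eigenvalue of exact order $p^\nu$. Conjugation by diagonal matrices produces at least $\varphi(p^\nu)/4$ distinct eigenvalues. As $\Gamma(q_0)$ has bounded index, $D\gg\prod_{p^\nu\|d}\varphi(p^\nu)/4\gg d^{1/2}$.
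\end{proof}

\subsection{Chains}\label{sec:chains}
Let $L$ be a large power of two. A \emph{chain} of length $m$ consists of sets $B_1,\dots,B_m$ of words and a non-zero vector $u\in\Z_{\ge0}^2$ with $|u|\ll L$. We require that the words in each $B_i$ have a common length and satisfy $L\le\ct g\le(A+1)L$. The \emph{norm} of the chain is a power of two $X\asymp L^m|u|$ with $X\ge L^m$. In statements about chains, implied constants may depend on $m$, and $L$ is large in terms of all fixed parameters. We write $Y\lesssim Y'$ for $Y\ll(\log L)^{O(1)}Y'$.

For $0\le j\le m$ put
$$P_j=L^{2j},\qquad X_j=X/L^j,\qquad\B_j=B_1\cdots B_j,$$
so that $|\B_j|\ll P_j^\delta$. We call $h\in\B_j$ a \emph{prefix} of \emph{level} $[h]=j$. Each element of $\B_i$ begins with exactly one prefix of each level $j\le i$, itself included. Define
$$f_j(\xi)=P_{m-j}^{-\delta}\sum_{g\in B_{j+1}\cdots B_m}e(\xi\cdot gu),\qquad f=f_0.$$
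Then $f_j$ is the sum attached to a chain of norm $X_j$, and
\begin{equation}\label{eq:rec}
f(\xi)=P_j^{-\delta}\sum_{g\in\B_j}f_j(g^T\xi).
\end{equation}

Chains arise as follows. Fix $k$ and choose $L$ with $L^k\asymp N$. Let $B$ be the set of words with $\ct g\ge L$ which have no shorter initial segment with this property. Each word is uniquely $g_1\cdots g_mh$ with $g_i\in B$ and $\ct h<L$. If $n(g)\asymp N$, then $k-1\le m\le k$ and $L^m\ct h\asymp N$. We fix $m$, $h$ and the lengths $|g_i|$, and put $u=hM_A\ee$. This distributes the words with $n(g)\asymp N$ among $O(L^2)$ disjoint chains of norm $X\asymp N$.

\section{The Furstenberg set estimate}\label{sec:furst}

Let $P$ be a power of two. A non-empty finite set $\PP$ of dyadic squares of side $1/P$ is a \emph{$(t,C)$-set} if each disc of radius $\rho\in[1/P,1]$ meets at most $C\rho^t|\PP|$ of them. A \emph{tube} is the union of the lines $y=\alpha x+\beta$, as $(\alpha,\beta)$ runs over such a square in $[-1,1]\times\mathbb R$. A set of tubes is an $(s,C)$-set if the corresponding set of squares is one.

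\begin{lem}[{Ren and Wang \cite[Theorem 4.1]{RW}}]\label{lem:RW}
Let $0<s\le1$, $0<t\le2$ and $\epsilon>0$. There is $\eta>0$ such that the following holds for large $P$. Let $\PP$ be a $(t,P^{4\eta})$-set of squares in $[0,1)^2$. For each $\mathsf p\in\PP$, let $\mathcal T(\mathsf p)$ be an $(s,P^{4\eta})$-set of $\asymp M$ tubes meeting $\mathsf p$. Then
$$\Big|\bigcup_{\mathsf p}\mathcal T(\mathsf p)\Big|\gg MP^{\min(t,(s+t)/2,1)-\epsilon}.$$
\end{lem}

We need a version which bounds the number of squares on every strip, after a few directions have been removed at each square.

\begin{lem}\label{lem:prune}
Let $s,t,\epsilon,\eta$ be as above, with $t\le2-s$. Consider a chain and a level $\ell\ge3/\eta$, and put $P=P_\ell$. Let $\PP$ be a $(t,L^5)$-set in $[0,1)^2$. After discarding at most $P^{-\eta}|\PP|$ squares, we can attach to each remaining square $\mathsf p$ a set $\HH(\mathsf p)$ of prefixes of level at most $\ell$ such that:
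\begin{enumerate}
\item $\sum_{h\in\HH(\mathsf p)}P_{[h]}^{-s}\le P^{-\eta}$;
\item for $g\in\B_\ell$, each strip of width $1/P$ perpendicular to $g\ee$ meets at most
$$|\PP|P^{-\min(t,(s+t)/2)+2\epsilon}$$
remaining squares $\mathsf p$ for which $g$ has no prefix in $\HH(\mathsf p)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $T(\mathsf p,g)$ be the tube containing the line of slope $-x(g)$ through the center of $\mathsf p$. This line is perpendicular to $g\ee$. Call $G\subset\B_\ell$ \emph{spread} if, for each prefix $h$, at most $P^{3\eta}P_{[h]}^{-s}|G|$ of its members begin with $h$. A disjoint union of spread sets is spread. By Lemma \ref{lem:dir}, the map $g\mapsto T(\mathsf p,g)$ has bounded multiplicity and takes a non-empty spread set to an $(s,O(L^2P^{3\eta}))$-set.

Suppose that $G$ has no non-empty spread subset. Choose a maximal $G'\subset G$ having at most $\lceil(P/P_{[h]})^s\rceil$ members beginning with each $h$. Then $|G'|<2P^{s-3\eta}$, since otherwise $G'$ would be spread. By maximality, each $g\in G$ has a prefix at which the limit is attained. The shortest such prefixes account for disjoint parts of $G'$. Hence they cover $G$ and satisfy
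\begin{equation}\label{eq:cover}
\sum_hP_{[h]}^{-s}\le P^{-s}|G'|\le2P^{-3\eta}.
\end{equation}

Put $\tau=\min(t,(s+t)/2)$ and $n_0=|\PP|P^{-\tau+3\epsilon/2}$. Start with $G(\mathsf p)=\B_\ell$ for every $\mathsf p$, and repeat the following three steps.

(a) Replace $G(\mathsf p)$ by a maximal spread subset, possibly empty. Cover the removed part as in \eqref{eq:cover}, and add this cover to $\HH(\mathsf p)$.

(b) Sort the squares with $G(\mathsf p)\ne\emptyset$ into classes according to the power of two $M$ with $M\le|G(\mathsf p)|<2M$. Discard each class with fewer than $P^{-2\eta}|\PP|$ squares.

(c) In each other class, call a tube \emph{heavy} if it equals $T(\mathsf p,g)$ for more than $n_0$ pairs with $\mathsf p$ in the class and $g\in G(\mathsf p)$. Remove $g$ from $G(\mathsf p)$ whenever $T(\mathsf p,g)$ is not heavy.

Step (c) removes at least half of the pairs of each class. If it did not, a positive proportion of the squares of the class would each have $\gg M$ heavy tubes. Lemma \ref{lem:RW} would then give $\gg MP^{\tau-\epsilon}$ heavy tubes, whereas there are at most $2M|\PP|/n_0$. So the process ends after $O(\log P)$ rounds. This gives (1) and the bound on the number of discarded squares. Every pair counted in (2) was removed in a step (c). The pairs belonging to one strip involve $O(1)$ tubes, so there are $O(n_0\log^2P)$ of them.
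\end{proof}

\section{Initial Setup for the Proof of Proposition \ref{prop:main}}\label{sec:setup}

We treat large and small values of $H(\theta)$ separately.

\begin{prop}\label{prop:large}
We have
$$\int_0^1|S(\theta)|^{p_0}\,d\theta\ll N^{2\delta p_0-1+\epsilon}\qquad\text{and}\qquad S(\theta)\ll N^{2\delta+\epsilon}H(\theta)^{-\delta^2/2}.$$
\end{prop}

\begin{prop}\label{prop:small}
There is $c>0$ such that, if $(a,q)=1$ and $q(1+|y|)\le N^c$, then
$$S\Big(\frac aq+\frac yN\Big)\ll\frac{N^{2\delta}}{q^2(1+|y|)}.$$
\end{prop}

\subsection{Proof of Proposition \ref{prop:main} and Theorem \ref{thm:mean}}
By Proposition \ref{prop:large}, the range $H(\theta)\ge N^c$ contributes $O(N^{2\delta p-1-\eta})$ for some $\eta>0$. This is acceptable, since we may assume $H\ll N^{1/2}$. Any other $\theta$ has the form $a/q+y/N$ with $(a,q)=1$ and $H(\theta)=q(1+|y|)$. By Proposition \ref{prop:small}, these contribute
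$$\ll N^{2\delta p-1}\sum_qq^{1-2p}\int_{q(1+|y|)\ge H}\frac{dy}{(1+|y|)^p}\ll N^{2\delta p-1}H^{-1/4},$$
because $p>4/3$. This proves Proposition \ref{prop:main}.

Take $H=1$ and sum over a smooth dyadic partition of unity. The $L^p$ norms are bounded by a geometric series. Since the partial sum operators are uniformly bounded on $L^p(\T)$, Theorem \ref{thm:mean} follows.

\subsection{Proof of Theorem \ref{thm:main}}
Let $s(a/q)$ be the mean of $e(an(g)/q)$ over $G_q$. For fixed $q$ and bounded $y$, Lemma \ref{lem:equi} gives
\begin{equation}\label{eq:major}
S\Big(\frac aq+\frac yN\Big)=N^{2\delta}\Big(s\Big(\frac aq\Big)\,2\delta C_\A\int_0^\infty V(x)x^{2\delta-1}e(xy)\,dx+o(1)\Big).
\end{equation}
We apply \eqref{eq:local} with $d=(q,q_0)$. It shows that $s(a/q)\ll q^{-2}$, and that for $k=2,3$,
$$\mathfrak S_k(n):=\sum_q\sum_{(a,q)=1}s\Big(\frac aq\Big)^ke\Big(-\frac{an}q\Big)=q_0\varrho_k(n)\prod_{p\nmid q_0}\Big(1+\frac{(-1)^kc_p(n)}{(p^2-1)^k}\Big).$$
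Here $\varrho_k(n)$ is the proportion of $k$-tuples in $G_{q_0}$ with $n(g_1)+\dots+n(g_k)\equiv n\pmod{q_0}$. Since $G_{q_0}M_A=G_{q_0}$, the numbers $n(g)$ and $\ct g$ occupy the same residue classes. So $\mathfrak S_k(n)\asymp1$ for $k$-admissible $n$. If $q_0=1$, then every residue class modulo every $q$ meets $\D_\A$, and all integers are admissible.

Take $N=n$, and choose $0\le V\le1$ with $V=1$ on $[\tau,1]$. By H\"older's inequality and Theorem \ref{thm:mean} with $p=3$, the terms of \eqref{eq:asym} with some $n_i\le\tau n$ contribute $O(\tau^{2\delta-1/3}n^{6\delta-1})$. Up to this error, the sum equals $\int_0^1S(\theta)^3e(-n\theta)\,d\theta$. We use Proposition \ref{prop:main} where $H(\theta)\ge H$, and \eqref{eq:major} elsewhere. Letting $n\to\infty$, then $H\to\infty$, and then $\tau\to0$, we obtain \eqref{eq:asym} with $\mathfrak S=\mathfrak S_3$ and
$$c_\A=(2\delta C_\A)^3\iint_{\substack{x_1,x_2>0\\x_1+x_2<1}}\big(x_1x_2(1-x_1-x_2)\big)^{2\delta-1}dx_1\,dx_2.$$

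For two summands, we argue in mean square over $N/2<n\le N$, using Parseval's identity and $p=4$. The terms with some $n_i\le\tau N$, and the range $H(\theta)\ge H$, give errors whose squares sum to $O((\tau+H^{-\eta})N^{8\delta-1})$. By \eqref{eq:major}, the remaining range contributes $\gg N^{4\delta-1}$ for each $2$-admissible $n$, uniformly for small $\tau$, once $H$ and then $N$ are large. Thus the number of exceptions is $O((\tau+H^{-\eta})N)$, which completes the proof.

\section{Averaging over determinants and the proof of Proposition \ref{prop:large}}\label{sec:det}

Fix a chain. A \emph{$j$-cell} is a dyadic square of side $1/X_j$ in $\T^2$, and we write $f_j^*(\mathsf c)=\sup_{\mathsf c}|f_j|$. Let $K_j$ be the least number such that the sum of $f_j^*$ over any $Z$ distinct $j$-cells is at most $K_jZ^{1-\delta/2}$, for every $Z$. Our main estimate is the following.

\begin{prop}\label{prop:res}
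For each $\epsilon>0$ there is $C(\epsilon)$, independent of $m$, such that every chain satisfies $K_0\ll L^{C(\epsilon)}X^\epsilon$.
\end{prop}

We record two consequences of the definition of $K_j$. The $i$th largest value of $f_j^*$ is at most $K_ji^{-\delta/2}$, so
\begin{equation}\label{eq:strong}
\sum_{\mathsf c}f_j^*(\mathsf c)^{2/\delta}\lesssim K_j^{2/\delta}.
\end{equation}
Next, let $\mathcal I$ be a finite set of pairs $(\xi,g)\in\T^2\times\B_j$, and put
$$W(\mathsf c)=W_{\mathcal I}(\mathsf c)=P_j^{-\delta}\#\{(\xi,g)\in\mathcal I:g^T\xi\in\mathsf c\}.$$
At most $\min(\|W\|_1/\lambda,\|W\|_2^2/\lambda^2)$ cells have $W>\lambda$. Integrating over $\lambda$, we get
\begin{equation}\label{eq:W}
P_j^{-\delta}\sum_{(\xi,g)\in\mathcal I}|f_j(g^T\xi)|\ll K_j\|W\|_1^{1-\delta}\|W\|_2^\delta.
\end{equation}

For the rest of this section we use the chains constructed in \S\ref{sec:chains}, with $k$ large in terms of $\epsilon$. Then $L\le N^\epsilon$, and Proposition \ref{prop:res} gives $K_j\ll N^\epsilon$ for all $j$. In particular, $\int|f|^{2/\delta}\ll N^{-2+\epsilon}$ by \eqref{eq:strong}. Summing over chains and dyadic ranges of $n$ proves Theorem \ref{thm:2d}, since restricting $n$ to an interval is a bounded operation on $L^{2/\delta}$.

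\begin{lem}\label{lem:values}
If $\Theta\subset\T$ consists of $Z$ points which are $1/X$-separated, then
$$\sum_{\theta\in\Theta}|f(\theta\ee)|\ll N^\epsilon Z^{1-1/p_0}.$$
Moreover, $f(\theta\ee)\ll N^\epsilon H(\theta)^{-\delta^2/2}$ for every $\theta$.
\end{lem}

\begin{proof}
Let $Q=P_j\le X^{2/3}$. We use \eqref{eq:rec} and \eqref{eq:W}, with $\mathcal I$ the set of all pairs $(\theta\ee,g)$. Clearly $\|W\|_1\ll Z$. The vectors $w_g=g^T\ee$ are primitive, have length $\asymp Q^{1/2}$, and each occurs $O(1)$ times. A $j$-cell has side $Q^{1/2}/X$, while the strands of the closed geodesic $\T w_g$ are $\asymp Q^{-1/2}$ apart. So for fixed $g$, a cell contains $O(1)$ of the points $\theta w_g$.

Suppose that $\theta w_g$ and $\theta'w_{g'}$ lie in the same cell. Taking the determinant with $w_{g'}$ gives $\|\theta\Delta\|\ll Q/X$, where $\Delta=\det(w_g,w_{g'})\ll Q$. Let $\rho(\Delta)$ be the number of pairs $g,g'$ with determinant $\Delta$. Then
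\begin{equation}\label{eq:W2}
\|W\|_2^2\ll Q^{-2\delta}\sum_{\theta\in\Theta}\ \sum_{\|\theta\Delta\|\ll Q/X}\rho(\Delta).
\end{equation}
Given $\Delta$ and $w_{g'}$, the vector $w_g$ is determined up to multiples of $w_{g'}$, and so up to $O(1)$ choices. Hence
$$\rho(\Delta)\ll Q^\delta,\qquad\sum_\Delta\rho(\Delta)\ll Q^{2\delta},\qquad\sum_\Delta\rho(\Delta)^2\ll Q^{3\delta}.$$

Choose $j$ with $Q\le Z^{1/(1+\delta)}<L^2Q$. This is allowed, since $Z\le X$. We majorize the condition on $\theta\Delta$ by a multiple of a Fej\'er kernel, say $\sum_{|l|\le X/Q}c_le(l\Delta\theta)$ with $c_l\ll Q/X$. For each $\theta$, the terms with $l\Delta=0$ contribute
$$\ll Q^\delta+Q^{1+2\delta}/X\ll Q^\delta.$$
In the other terms we fix $n=l\Delta\ll X$ and regard $\Delta$ as a divisor of $n$. They form a trigonometric polynomial $\sum_na_ne(n\theta)$, where
$$a_n=\sum_{l\Delta=n}c_l\rho(\Delta),\qquad\sum_n|a_n|^2\ll N^\epsilon\sum_l|c_l|^2\sum_\Delta\rho(\Delta)^2\ll N^\epsilon\frac{Q^{1+3\delta}}X.$$
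By the Cauchy--Schwarz inequality and the large sieve, its sum over $\Theta$ is
$$\ll N^\epsilon(ZQ^{1+3\delta})^{1/2}\le N^\epsilon ZQ^\delta.$$
Therefore $\|W\|_2^2\ll N^\epsilon ZQ^{-\delta}$, and \eqref{eq:W} gives the bound $N^\epsilon Z^{1-\delta/2}Q^{-\delta^2/2}$. The first claim follows, because
$$\frac\delta2+\frac{\delta^2}{2(1+\delta)}=\frac1{p_0}.$$

For the second claim we may assume $H(\theta)\ge L$. Take $\Theta=\{\theta\}$ and $LQ\le H(\theta)<L^3Q$. A term $\Delta\ne0$ in \eqref{eq:W2} would force $H(\theta)\ll Q$, which is false. Hence $\|W\|_2^2\ll Q^{-\delta}$, and \eqref{eq:W} finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:large}}
As in \eqref{eq:strong}, Lemma \ref{lem:values} implies that $\int_0^1|f(\theta\ee)|^{p_0}d\theta\ll N^{-1+\epsilon}$. By Fourier inversion,
$$S(\theta)=\sum_{\rm chains}L^{2\delta m}\int_{-\infty}^\infty\widehat V(y)f\big((\theta+y/N)\ee\big)\,dy.$$
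There are $O(L^2)$ chains, $L^m\ll N$, and $H(\theta+y/N)\ge H(\theta)/(1+|y|)$. Both estimates follow.

\section{Proof of Proposition \ref{prop:res}}\label{sec:res}

Fix a small $\epsilon>0$, and let $I$ be an integer which is large in terms of $\epsilon$. In this section, the constants in exponents $O(\epsilon)$ are absolute. We shall prove that
\begin{equation}\label{eq:induct}
K_0\lesssim L^{4I}+\max_{1\le j\le\min(I,m)}P_j^{O(\epsilon)}K_j.
\end{equation}
Applying this to the shorter chains in turn gives $K_0\lesssim L^{4I}X^{O(\epsilon)}$, as required.

Let $E\subset\T^2$ consist of $Z$ points in distinct $0$-cells. By Lemma \ref{lem:dir}, each frequency of $f$ occurs $O(1)$ times. So the large sieve gives $\sum_E|f|\ll Z^{1/2}XL^{-\delta m}$. This is $O(L^{4I}Z^{1-\delta/2})$ unless
\begin{equation}\label{eq:Zsmall}
Z\le X^2P_I^{-3}.
\end{equation}
We assume \eqref{eq:Zsmall} from now on. It implies that $m\ge I$.

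A \emph{$j$-box} is a dyadic square of side $P_j/X$, and it is \emph{occupied} if it meets $E$. Call $E$ \emph{uniform} if there are numbers $1=N_0\le N_1\le\dots\le N_I$ such that every occupied $j$-box contains $\asymp N_j$ points of $E$. Any $E$ is a disjoint union of $\lesssim1$ uniform sets. To see this, take $j=1,\dots,I$ in turn, and split each current piece by sorting its $j$-boxes according to the dyadic size of their number of occupied $(j-1)$-boxes. For uniform sets we have the following two lemmas.

\begin{lem}\label{lem:dense}
If $N_j\ge P_j^{2-\delta}$ for some $1\le j\le I$, then $\sum_E|f|\lesssim K_jZ^{1-\delta/2}$.
\end{lem}

\begin{lem}\label{lem:sparse}
If $N_j\le P_j^{2-\delta}$ for all $j\le I$, then after discarding at most $Z/4$ points of $E$ we have
$$\sum_E|f|\ll Z^{1-\delta/2}\max_{1\le j\le I}P_j^{O(\epsilon)}K_j.$$
\end{lem}

Apply these to the uniform pieces of a general $E$. The discarded points contribute at most $K_0(Z/4)^{1-\delta/2}\le\frac12K_0Z^{1-\delta/2}$. Taking the supremum over $E$ gives \eqref{eq:induct}.

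\subsection{Proof of Lemma \ref{lem:dense} -- Locally dense sets}
Put $P=P_j$. Choose $\psi(y)\asymp(1+|y|)^{-4}$ on $\mathbb R^2$ with $\widehat\psi$ compactly supported. Let $\Psi$ be the periodization of $\sum_{\xi_0}\psi((\xi-\xi_0)X/P)$, where $\xi_0$ runs over the centers of the occupied $j$-boxes. Then
$$\Psi\ll1,\qquad\int\Psi\ll\frac Z{N_j}\frac{P^2}{X^2}\le\frac{ZP^\delta}{X^2}.$$
The frequencies of $f$ are $O(X)$, so $|f(\xi)|^2\ll X^2\int_{\mathbb R^2}|f(\xi+y)|^2(1+X|y|)^{-4}dy$. Summing over $E$, we get $\sum_E|f|^2\ll X^2\int|f|^2\Psi$.

We insert \eqref{eq:rec} and expand the square. The frequencies of $f_j\circ g^T$ have length $\asymp X$ and coordinate ratio $x(g)+O(1/P)$. Those of $\Psi$ are $O(X/P)$. So a cross term vanishes unless $x(g)-x(g')\ll1/P$, which leaves $O(1)$ words $g'$ for each $g$. Consequently
$$\sum_E|f|^2\ll P^{1-2\delta}\sum_{\mathsf c}Y(\mathsf c)f_j^*(\mathsf c)^2,\qquad Y(\mathsf c)=X_j^2\int_{\mathsf c}\sum_{g\in\B_j}\Psi\circ g^{-T}.$$
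Here $\|Y\|_\infty\ll P^\delta$. Lemma \ref{lem:temp} gives $\|Y\|_2^2\lesssim X_j^2P^\delta\int\Psi\ll ZP^{2\delta-1}$, where \eqref{eq:Zsmall} absorbs the contribution of the mean of $\Psi$. By H\"older's inequality and \eqref{eq:strong},
$$\sum_{\mathsf c}Y(\mathsf c)f_j^*(\mathsf c)^2\lesssim K_j^2\|Y\|_{1/(1-\delta)}\le K_j^2\|Y\|_\infty^{2\delta-1}\|Y\|_2^{2-2\delta}\lesssim K_j^2P^{2\delta-1}Z^{1-\delta}.$$
Thus $\sum_E|f|^2\lesssim K_j^2Z^{1-\delta}$, and the lemma follows from the Cauchy--Schwarz inequality.

\subsection{Proof of Lemma \ref{lem:sparse} -- Locally sparse sets}
We first bound $\|W\|_2$ away from a small family of prefixes.

\begin{lem}\label{lem:light}
Let $0<s\le1-\delta$. There is $\kappa=\kappa(s,\epsilon)\in(0,1)$ such that the following holds for $1/\kappa\le i\le I$. After discarding $o(Z)$ points of $E$ (as $L\to\infty$), we can attach to each remaining point $\xi$ a set $\HH(\xi)$ of prefixes, with levels in $[\kappa i,i]$ and with at most $P_j^s$ members of each level $j$, such that
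$$\|W_{\mathcal I}\|_2^2\ll P_i^{1-\delta-s+O(\epsilon)}Z.$$
Here $\mathcal I$ is the set of pairs $(\xi,g)$ for which $g\in\B_i$ has no prefix in $\HH(\xi)$.
\end{lem}

\begin{proof}
Choose $2-\delta=t_0>t_1>\dots>t_J=0$, with gaps at most $\epsilon$ and $J\ll1/\epsilon$, so that $s$ is one of the $t_l$. Let $b_l$ maximize $N_jP_j^{-t_l}$ over $0\le j\le i$. We may take $b_0=0$, by the hypothesis of Lemma \ref{lem:sparse}, and $b_J=i$. The $b_l$ are non-decreasing.

Fix $l\ge1$, and write $a=b_{l-1}$, $b=b_l$, $\ell=b-a$ and $t=t_l$. The maximality of $b$ and of $a$ gives
$$N_j\le N_b(P_j/P_b)^t\quad(a\le j\le b),\qquad P_\ell^t\le N_b/N_a\le P_\ell^{t+\epsilon}.$$
So the occupied $a$-boxes in an occupied $b$-box form, after rescaling, a $(t,L^5)$-set of $O(P_\ell^{t+\epsilon})$ squares of side $1/P_\ell$. If $t>0$ and $\ell\ge\epsilon^2i$, we apply Lemma \ref{lem:prune} in each occupied $b$-box. We discard the points in the discarded $a$-boxes, and we put in $\HH(\xi)$ the prefixes attached to the $a$-box of $\xi$. By part (1) of that lemma, these prefixes have level at least $\eta\epsilon^2i$. Doing this for all such $l$ gives sets $\HH(\xi)$ of the required kind, if $\kappa$ is small enough.

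Let $g\in\B_i$ and let $\mathsf c$ be an $i$-cell. The set $g^{-T}\mathsf c$ lies in a rectangle of width $O(1/X)$ and length $O(P_i/X)$ which is perpendicular to $g\ee$. We count its points $\xi$ with $(\xi,g)\in\mathcal I$. The rectangle meets $O(1)$ $i$-boxes. Its intersection with a $b$-box lies in $O(1)$ strips of width $P_a/X$ perpendicular to $h\ee$, where $h$ is the prefix of $g$ of level $\ell$. By part (2) of Lemma \ref{lem:prune}, the points being counted occupy
$$\ll P_\ell^{\max(0,(t-s)/2)+3\epsilon}$$
$a$-boxes in that $b$-box. For $t=0$ the same bound is trivial. For $\ell<\epsilon^2i$ we use the trivial bound $P_\ell^2$, and these short ranges cost $P_i^{O(\epsilon)}$ in total. Now let $b$ denote the maximizer belonging to $t_l=s$. Multiplying over $l$, we find that the number of points is
$$\ll n:=(N_bP_b^{-s})^{1/2}P_i^{O(\epsilon)}.$$

Let $U=E+\bigcup_{g\in\B_i}g^{-T}[-1/X_i,1/X_i]^2$. The part of $U$ coming from one occupied $b$-box, and from the words $g$ with a given prefix of level $i-b$, lies in a rectangle with sides $O(P_b/X)$ and $O(P_i/X)$. Hence
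$$|U|\ll\frac Z{N_b}\Big(\frac{P_i}{P_b}\Big)^\delta\frac{P_bP_i}{X^2}.$$
In particular $|U|\ll1/P_i$, by \eqref{eq:Zsmall}. If $g^{-T}\mathsf c$ meets $E$, then it is contained in $U$. Thus
$$W(\mathsf c)\ll nP_i^{-\delta}\sum_{g\in\B_i}1_U(g^{-T}\zeta)\qquad\text{for every }\zeta\in\mathsf c.$$
We square, integrate over $\zeta$, and apply Lemma \ref{lem:temp}. Since $X_i^2=X^2/P_i$, this gives
$$\|W\|_2^2\lesssim X_i^2n^2P_i^{-\delta}|U|\ll P_b^{1-\delta-s}P_i^{O(\epsilon)}Z.$$
The lemma follows, as $b\le i$ and $s\le1-\delta$.
\end{proof}

We now prove Lemma \ref{lem:sparse}. Put $R=\lceil1/\epsilon\rceil$ and $s_r=(1-\delta)(1-r/R)$. Let $\kappa$ be the least of the numbers $\kappa(s_r,\epsilon)$ with $0\le r<R$, and take $I\ge\kappa^{-R}$. For each such $r$ we apply Lemma \ref{lem:light} to $E$, with $s=s_r$ and with every $i\in[\kappa^rI,I]$. In all, $o(Z)$ points are discarded. Let $\HH_r(\xi)$ be the union over $i$ of the resulting families. It has $O(P_j^{s_r})$ members of each level $j$, and all of its levels are at least $\kappa^{r+1}I$.

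Let $\mathcal G(\xi)$ consist of the members of $\B_I\cup\bigcup_r\HH_r(\xi)$ which have no shorter prefix in this union. Each word in $\B_I$ has exactly one prefix in $\mathcal G(\xi)$, so
$$f(\xi)=\sum_{h\in\mathcal G(\xi)}P_{[h]}^{-\delta}f_{[h]}(h^T\xi).$$
We sort the pairs $(\xi,h)$ by $j=[h]$ and by the largest $r$ with $h\in\HH_r(\xi)$, putting $r=-1$ if there is none. There are $O(1)$ classes, and we apply \eqref{eq:W} to each. If $r<R-1$, then $h$ has no prefix in $\HH_{r+1}(\xi)$, so the bound of Lemma \ref{lem:light} holds with $i=j$ and $s=s_{r+1}$.

For $r=-1$ we have $j=I$, $\|W\|_1\ll Z$ and $\|W\|_2^2\ll P_j^{O(\epsilon)}Z$, which suffices. For $r\ge0$ we have
$$\|W\|_1\ll P_j^{s_r-\delta}Z,\qquad\|W\|_2^2\ll P_j^{1-\delta-s_r+O(\epsilon)}Z.$$
When $r=R-1$, the second bound follows from the first, because $s_r\le\epsilon$ and trivially $\|W\|_\infty\ll P_j$. The class therefore contributes $\ll K_jP_j^{\phi(s_r)+O(\epsilon)}Z^{1-\delta/2}$, where
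$$\phi(s)=(1-\delta)(s-\delta)+\tfrac12\delta(1-\delta-s).$$
This function is linear, with $\phi(0)=-\delta(1-\delta)/2$ and $\phi(1-\delta)=(1-\delta)(1-2\delta)$. Both values are negative, since $\delta>1/2$. This proves Lemma \ref{lem:sparse}, and with it Proposition \ref{prop:res}.

\section{Proof of Proposition \ref{prop:small}}\label{sec:small}

We use the factorization $g=g_1\cdots g_mh$ of \S\ref{sec:chains}, with $k$ a large constant, but we no longer fix the lengths $|g_i|$. Fix $m$ and $h$, and let $u=hM_A\ee$. Write $n=\ee\cdot g_1\cdots g_mu$ and $T=1+|t|$.

\begin{lem}\label{lem:decay}
If $k$ is large enough and then $c>0$ is small enough, we have for $d,T\le N^{2c}$ that
$$\Big\|L^{-2\delta m}\sum_{g_1,\dots,g_m\in B}n^{it}\pi_d(g_1\cdots g_m)\Big\|\ll(dT)^{-10}.$$
\end{lem}

\begin{proof}
Since $g=\ct g(x(g),1)^T(y(g),1)+O(1/\ct g)$, we have
$$n=\big(1+O(L^{-2})\big)\big(y(g_m)u_1+u_2\big)\prod_{i\le m}\ct{g_i}\prod_{i<m}\big(1+y(g_i)x(g_{i+1})\big).$$
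Give each point of $B$ the mass $L^{-2\delta}$. On square summable functions from $B$ to the space of $\pi_d$, define
$$\mathcal DF(g)=\ct g^{it}\pi_d(g)F(g),\qquad\mathcal KF(g)=L^{-2\delta}\sum_{g'\in B}\big(1+y(g)x(g')\big)^{it}F(g').$$
The operator $\mathcal D$ is unitary, and the norm in the lemma is $\ll\|(\mathcal D\mathcal K)^{m-1}\|+TL^{-2}$. So it suffices to show that $\|\mathcal K\mathcal D\mathcal K\|\ll(dT)^{-\eta}$, for some $\eta>0$ depending only on $\A$.

Our first bound is the elementary form of the fractal uncertainty principle (compare \cite{DZ}). By Lemma \ref{lem:dir}, confining $x(g)$ or $y(g)$ to an interval of length $1/T$ leaves mass $O(T^{-\delta})$. Write $\mathcal KF(g)=\Phi(y(g))$, where $\Phi(y)$ is the sum above with $y$ in place of $y(g)$. Sobolev's inequality on such intervals gives
$$\|\mathcal KF\|^2\ll T^{1-\delta}\int_0^1\big(|\Phi|^2+T^{-2}|\Phi'|^2\big)\,dy.$$
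We insert a smooth majorant supported in $(-1/2,2)$, expand the squares, and integrate by parts twice. The resulting kernel is $O((1+T|x(g)-x(g')|)^{-2})$, so the integral is $O(T^{-\delta}\|F\|^2)$. Hence $\|\mathcal K\|\ll T^{1/2-\delta}$.

For a second bound, we expand a smooth periodic extension of $(1+yx)^{it}$ in a Fourier series. This gives
$$\|\mathcal K\mathcal D\mathcal K\|\ll T^{O(1)}\sup_{|\alpha_g|\le1}\Big\|L^{-2\delta}\sum_{g\in B}\alpha_g\pi_d(g)\Big\|.$$
By the Cauchy--Schwarz inequality, the square of the supremum is at most a constant times the supremum of $L^{-2\delta}\sum_{g\in B}|(\pi_d(g)z,z')|^2$ over unit vectors $z,z'$. Choose $j\asymp\log2d$ so that the bound in Lemma \ref{lem:gap} is $O(d^{-1/2})$. For small $c$, each $g\in B$ has more than $j$ letters. Write $g=g'g''$ with $|g'|=j$. There are $O(j)$ dyadic ranges $\ct{g'}\asymp Y$, and in each of them $g''$ runs over $O((L/Y)^{2\delta})$ words. We apply Lemma \ref{lem:gap} for each fixed $g''$, and obtain the bound $O(d^{-1/2}\log2d)$. Altogether,
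$$\|\mathcal K\mathcal D\mathcal K\|\ll\min\big(T^{1-2\delta},\,T^{O(1)}d^{-1/5}\big)\ll(dT)^{-\eta}.\qedhere$$
\end{proof}

Let $F(g)=e(a\,\ee\cdot gu/q)$. For $d\mid q$, let $F_d(g)$ be its average over $g\Gamma(d)$, and put $F^{(d)}=\sum_{d'\mid d}\mu(d/d')F_{d'}$. Then $F=\sum_{d\mid q}F^{(d)}$, and $F^{(d)}$ lies in the space of $\pi_d$. By \eqref{eq:local}, $F^{(d)}\ll(d/q)^2$, so its $\ell^2$ norm is $O(d^{7/2}q^{-2})$. Also, $F^{(d)}(g)$ is the value of $\pi_d(g)F^{(d)}$ at the identity. For $T\le N^{2c}$, Lemma \ref{lem:decay} therefore gives
\begin{equation}\label{eq:last}
\sum_{g_1,\dots,g_m\in B}e\Big(\frac{an}q\Big)n^{it}\ll L^{2\delta m}\sum_{d\mid q}\frac{d^{7/2}}{q^2(dT)^{10}}\ll\frac{L^{2\delta m}}{q^2T^{10}}.
\end{equation}

By Mellin inversion, $V(x)e(xy)=\int V_y(t)x^{it}dt$. Integration by parts shows that $V_y(t)\ll T/(1+|y|)$, and that $V_y(t)\ll_j((1+|y|)/T)^j$ for every $j$. The second bound makes the range $T>N^{2c}$ negligible. We integrate \eqref{eq:last} against $V_y(t)N^{-it}$ over the remaining range, using the first bound. Finally we sum over the two values of $m$ and over the $O((N/L^m)^{2\delta})$ words $h$. This proves Proposition \ref{prop:small}.

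\end{document}
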